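\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\DeclareMathOperator*{\osc}{osc}

\title[Sharp Partial Regularity for Quotient Equations]
{Sharp Partial Regularity for Hessian Quotient Equations with
H\"older Right-Hand Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1\le l<k\le n$ and let $u$ be a $k$-convex viscosity solution of
\[ \frac{\sigma_k(D^2u)}{\sigma_l(D^2u)}=f(x), \]
where $f$ is positive and of class $C^{0,\alpha}$, $0<\alpha<1$. We prove that $u$ is locally Lipschitz, and that it is $C^{2,\alpha}$ outside a closed set of Hausdorff dimension at most $n-\alpha$. Both conclusions are optimal for every $n,k,l$ and $\alpha$. Neither convexity nor semi-convexity is assumed. The proof estimates the relative oscillation of $\Delta u$ by means of cutoff functions that are built from the solution, one scale at a time. The same sharp bound holds for the Lagrangian mean curvature equation with H\"older supercritical phase. For $k-l\le2$ we also show that an interior Hessian estimate in terms of $\|f\|_{C^{0,\alpha}}$ and $\|u\|_{C^{1,\beta}}$ holds exactly when $\alpha+\beta>1$.
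\end{abstract}

\maketitle

\section{Introduction}

We study the interior regularity of the Hessian quotient equation
\begin{equation}\label{eq:main}
 Q(D^2u):=\frac{\sigma_k(D^2u)}{\sigma_l(D^2u)}=f(x),\qquad 1\le l<k\le n,
\end{equation}
in an open set $\Omega\subset\R^n$. Here $f$ is positive and $\sigma_j(X)$ is the $j$-th elementary symmetric function of the eigenvalues of a symmetric matrix $X$. A $C^2$ function is \emph{$k$-convex} if its Hessian lies in the cone
\[ \Gamma_k=\{X:\ \sigma_j(X)>0,\ j=1,\dots,k\}. \]
Extended by zero outside $\Gamma_k$, the operator $Q$ is continuous and degenerate elliptic. A \emph{$k$-convex viscosity solution} is a continuous viscosity solution for this extension.

Ji--Liang \cite{JL} proved an interior Hessian estimate for semi-convex solutions of $\sigma_2/\sigma_1=f$ with Lipschitz $f$. They also found, for each $\alpha<1$, a solution with $f\in C^{0,\alpha}$ that is singular on a hyperplane. Thus Schauder theory fails for \eqref{eq:main}. Our main theorem determines how large the set on which it fails can be.

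\begin{theorem}\label{thm:main}
Let $1\le l<k\le n$, $0<\alpha<1$, and let $f\in C^{0,\alpha}_{\rm loc}(\Omega)$ be positive. Every $k$-convex viscosity solution $u$ of \eqref{eq:main} is locally Lipschitz, and there is a relatively closed set $\Sigma\subset\Omega$ such that
\[ u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma),\qquad \dim_{\mathcal H}\Sigma\le n-\alpha . \]
\end{theorem}

We call the smallest such $\Sigma$ the singular set. The method also applies to the Lagrangian mean curvature equation with supercritical phase,
\begin{equation}\label{eq:lag}
 \Theta(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\psi(x),\qquad
 \frac{(n-2)\pi}2<\psi<\frac{n\pi}2 .
\end{equation}

\begin{theorem}\label{thm:lag}
Let $n\ge2$, $0<\alpha<1$ and $\psi\in C^{0,\alpha}_{\rm loc}(\Omega)$. Then the conclusions of Theorem~\ref{thm:main} hold for every viscosity solution of \eqref{eq:lag}.
\end{theorem}

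The example of Ji--Liang is of class $C^{1,1-\alpha}$. Our next result shows that, for their equation, a bound in any better H\"older space restores the Hessian estimate.

\begin{theorem}\label{thm:estimate}
Let $1\le l<k\le n$, $m=\max\{k-l,2\}$, and let $\alpha,\beta\in(0,1)$ satisfy
\[ \beta>\max\{1-\alpha,\ 1-2/m\}. \]
If $u\in C^2(\overline B_1)$ is a $k$-convex solution of \eqref{eq:main} with $\inf f>0$, then
\[ \sup_{B_{1/2}}|D^2u|\le
 C\big(n,k,l,\alpha,\beta,\inf f,\|f\|_{C^{0,\alpha}(B_1)},[Du]_{C^{0,\beta}(B_1)}\big). \]
\end{theorem}

The following examples show that the dependence on $\alpha$ in these theorems is optimal.

\begin{theorem}\label{thm:examples}
For all $1\le l<k\le n$ and $0<\alpha<1$, equation \eqref{eq:main} has a convex viscosity solution in $B_2$, with positive $f\in C^{0,\alpha}(\overline B_2)$, which is not $C^1$ and whose singular set has Hausdorff dimension $n-\alpha$. The same is true of \eqref{eq:lag}. Moreover, the estimate of Theorem~\ref{thm:estimate} is false for $\beta\le1-\alpha$.
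\end{theorem}

\begin{remark}
Theorem~\ref{thm:estimate} is an a priori estimate for classical solutions. When $k-l\le 2$ its hypothesis reads $\alpha+\beta>1$. The second exponent comes from singularities of Pogorelov type, as in Urbas' theorem \cite{Urb} for the Monge--Amp\`ere equation. We do not know whether $\mathcal H^{n-\alpha}(\Sigma)=0$ in Theorem~\ref{thm:main}.
\end{remark}

We recall what is known. The interior Hessian estimate for $\sigma_2(D^2u)=1$ is due to Warren--Yuan \cite{WY} for $n=3$, to Shankar--Yuan \cite{SY} for $n=4$, and to Li--Wu \cite{LW1} in all dimensions. Chen--Zhou--Zhu \cite{CZZ} then obtained full $C^{2,\alpha}$ regularity for $\sigma_2(D^2u)=f$ with positive $f\in C^{0,\alpha}$. For constant $f$, a shift of the Hessian noticed by Lu--Sroka \cite{LS} reduces $\sigma_2/\sigma_1$ to $\sigma_2$. For general quotients with $k-l\le2$, Hessian estimates were proved by Dong--Zhang \cite{DZ} for semi-convex solutions with $f\in C^2$, and by Qiu--Yan \cite{QY} for $k$-convex solutions with constant $f$; see also Li--Wu \cite{LW2}. For $k-l\ge3$, Lu \cite{Lu} constructed singular solutions with smooth $f$. For \eqref{eq:lag}, singular solutions with H\"older phase and regularity criteria for convex solutions are given by Bhattacharya--Shankar \cite{BS}.

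When singular solutions exist, one asks for the size of the singular set. Mooney \cite{Moo} proved the optimal bound $\mathcal H^{n-1}(\Sigma)=0$ for the Monge--Amp\`ere equation. Savin's theorem \cite{Sav}, combined with second differentiability, gives singular sets of measure zero (see \cite{SY}), and of dimension less than $n$ for uniformly elliptic $C^1$ operators \cite{ASS}. For \eqref{eq:main} and \eqref{eq:lag} with H\"older data, the optimal dimension appears to have been unknown even for convex solutions in the plane.

We now describe the proof of Theorem~\ref{thm:main}. Since $f$ cannot be differentiated, no Jacobi inequality is available. We work instead with
\begin{equation}\label{eq:delta}
 \delta_h(x)=\fint_{B_h(x)}u-u(x).
\end{equation}
A quantitative concavity inequality shows that $\delta_h$ is a subsolution of the linearized equation, up to an error $h^\alpha\sigma_l$, with a gain that controls the relative oscillation of $\Delta u$ at scale $h$. As in \cite{JL}, we use that the linearization of $\sigma_k-f\sigma_l$ is divergence free up to terms containing $Df$. We replace $f$ there by a Lipschitz minorant.

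The main difficulty is that the resulting drift term is too large where $\delta_h\gg h^{2-\alpha}$. This region has to be removed, and a Euclidean cutoff at scale $h$ costs too much energy. We therefore truncate $\delta_h$ itself, and estimate the energy of the cutoff at one scale by using the cutoff from the preceding scale. A gradient estimate for bounded $f$ makes this recursion a contraction. The outcome is a fractional differentiability estimate. As in Mingione's work \cite{Min} on elliptic systems, it bounds the dimension of the set of non-Lebesgue points, here of $\Delta u$. Savin's theorem shows that all other points are regular.

Section~2 contains the algebraic inequalities, and Section~3 the gradient estimate and the flatness lemma. The energy estimate is proved in Section~4. Sections~5--8 prove Theorems~\ref{thm:main}--\ref{thm:examples} in turn.

\section{Algebraic inequalities for the quotient operator}

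Write $T_{j-1}=D\sigma_j$ for the Newton tensors, $X:Y=\tr(XY)$, and $\sigma_{j;i}=\sigma_j(\lambda)|_{\lambda_i=0}$. Set
\[ q_j=\frac{\sigma_j}{\sigma_{j-1}},\qquad F=Q^{1/(k-l)},\qquad
 G=T_{k-1}-QT_{l-1}=\sigma_k\sum_{j=l+1}^kD\log q_j . \]
We use the following standard facts on $\Gamma_k$; see \cite{Gar,CNS,Tru}.
\begin{itemize}
\item For $0\le i<j\le k$, the function $(\sigma_j/\sigma_i)^{1/(j-i)}$ is increasing, concave and homogeneous of degree one on $\Gamma_j$, and tends to zero on $\partial\Gamma_j$. In particular $F(X+tI)\ge F(X)+tF(I)$ for $t\ge0$.
\item For $j\le k$ we have $T_{j-1}(X)>0$ and $T_{j-1}(X):Y>0$. The tensor $T_{j-1}(D^2u)$ is divergence free.
\item The Newton--Maclaurin inequalities give $q_{j+1}\le Cq_j$ for $j<k$. Since $k\ge2$, we have $|X|\le\tr X$.
\end{itemize}
In this section $X\in\Gamma_k$, and the constants $c,C>0$ depend only on $n,k,l$ and on positive upper and lower bounds for $Q(X)$. As $Q=q_{l+1}\cdots q_k$, the last item implies
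\begin{equation}\label{eq:lower}
 q_{l+1}(X)\ge c,\qquad \tr X\ge c,\qquad \sigma_k(X)\ge c,\qquad q_j(X)\le C|X| .
\end{equation}

The first lemma adapts a computation from \cite[Section 2]{QY}.

\begin{lemma}[Ellipticity]\label{lem:ell}
We have $T_{l-1}(X)^2\le C\sigma_l(X)\,G(X)$. If $\gamma_0$ is the least eigenvalue of $D\log Q(X)$ and $m=\max\{k-l,2\}$, then
\[ 1\le C|X|^2\gamma_0,\qquad \tr D\log Q(X)\le C|X|^m\gamma_0 . \]
\end{lemma}

\begin{proof}
Let $X$ be diagonal and put $q=q_{l+1}$. By Newton's inequality,
\[ \frac{\sigma_{l;i}-q\,\sigma_{l-1;i}}{\sigma_l}=\partial_iq
 =\frac{\sigma_{l;i}^2-\sigma_{l-1;i}\,\sigma_{l+1;i}}{\sigma_l^2}
 \ge c\,\frac{\sigma_{l;i}^2}{\sigma_l^2}. \]
In particular $\sigma_{l;i}\ge q\,\sigma_{l-1;i}$. Hence
\[ G_{ii}\ge\sigma_k\,\frac{\partial_iq}q\ge c\,Q\,q\,\frac{\sigma_{l-1;i}^2}{\sigma_l}, \]
which is the first assertion. Also
$\sigma_l=\sigma_{l;i}+\lambda_i\sigma_{l-1;i}\le C\sigma_{l;i}|X|/q$,
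so $\gamma_0\ge cq|X|^{-2}\ge c|X|^{-2}$. Finally, $\tr D\log Q\le C/q_k$. If $k-l\ge2$, then $1/q_k=q_{l+1}\cdots q_{k-1}/Q\le Cq|X|^{m-2}$. If $k-l=1$, then $1/q_k\le Cq$. The last assertion follows.
\end{proof}

Put
\[ \Phi(t)=\frac{(t-1)_+^2}{t},\qquad t>0 . \]
The point of the next lemma is that its constant does not depend on the size of the matrices.

\begin{lemma}[Quantitative concavity]\label{lem:concave}
For all $X,Y\in\Gamma_k$,
\begin{equation}\label{eq:concave}
 G(X):(Y-X)\ \ge\ \sigma_k(X)\log\frac{Q(Y)}{Q(X)}+c\,\Phi\Big(\frac{\tr Y}{\tr X}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $q=q_{l+1}$ and $\varphi(t)=t-1-\log t\ge0$.

\medskip\noindent\textbf{Step 1. Adjacent quotients.}
We claim that if $q(X)=q(Y)=1$, then
\begin{equation}\label{eq:adjacent}
 \sigma_l(X)\,Dq(X):(Y-X)\ge a_0\,\varphi(\tr Y/\tr X),
\end{equation}
where $a_0=a_0(n,l)>0$. We use the shift of \cite{QY}, which leads to an operator of the type considered in \cite{GZ}. Let $\tau=1/(2n)$. Since $\tr Dq\le n-l$, we have $q(X-tI)\ge1/2$ for $t\le\tau$, as long as $X-tI\in\Gamma_{l+1}$. Thus $B=X-\tau I$ lies in $\Gamma_{l+1}$, and so does $B'=Y-\tau I$. For any symmetric $Z$,
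\begin{gather*}
 (\sigma_{l+1}-\sigma_l)(Z+\tau I)=\sigma_{l+1}(Z)-\sum_{j=0}^la_j\sigma_j(Z),\\
 a_j=\binom{n-j}{l-j}\tau^{l-j}\Big(1-\frac{(n-l)\tau}{l+1-j}\Big)>0 .
\end{gather*}
Let $H=q-\sum_{j=0}^la_j\sigma_j/\sigma_l$. Then $H(B)=H(B')=0$ and $\sigma_l(B)DH(B)=\sigma_l(X)Dq(X)$. For $j<l$, the function $\sigma_j/\sigma_l$ is a negative power of a positive concave function, so it is convex. Hence $H+a_0/\sigma_l$ is concave. Its tangent inequality at $B$, multiplied by $\sigma_l(B)$, reads
\[ \sigma_l(X)Dq(X):(Y-X)\ge
 a_0\Big[\frac{\sigma_l(B)}{\sigma_l(B')}-1+\frac{T_{l-1}(B):(B'-B)}{\sigma_l(B)}\Big]. \]
By G{\aa}rding's theory \cite{Gar}, $\sigma_l(B'-\nu B)=\sigma_l(B)\prod_{i=1}^l(\nu_i-\nu)$ with $0<\nu_1\le\dots\le\nu_l$, and both $B'-\nu_1B$ and $\nu_lB-B'$ lie in $\overline\Gamma_l$. The bracket equals
\[ \prod_i\nu_i^{-1}-1+\sum_i(\nu_i-1)\ \ge\ \sum_i\varphi(\nu_i). \]
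Since $\nu_1\le\tr B'/\tr B\le\nu_l$ and $\varphi$ is convex, this is at least $\varphi(\tr B'/\tr B)$. Finally, $\tr Y/\tr X$ lies between $1$ and $\tr B'/\tr B$. This proves \eqref{eq:adjacent}.

\medskip\noindent\textbf{Step 2. The general case.}
Let $s_j=q_j(Y)/q_j(X)$. Then
\[ \frac{G(X):(Y-X)}{\sigma_k(X)}-\log\frac{Q(Y)}{Q(X)}
 =\sum_{j=l+1}^k\Big[\frac{Dq_j(X):Y}{q_j(X)}-1-\log s_j\Big]. \]
Each term is nonnegative, because $Dq_j(X):Y\ge q_j(Y)$. Put $s=s_{l+1}$ and $t=\tr Y/\tr X$, and apply \eqref{eq:adjacent} to $X/q(X)$ and $Y/q(Y)$. The term $j=l+1$ is then at least
\[ \varphi(s)+a_0\frac{q(X)^l}{\sigma_l(X)}\,s\,\varphi(t/s)
 \ \ge\ \frac{c}{\sigma_k(X)}\big[\varphi(s)+s\,\varphi(t/s)\big], \]
by \eqref{eq:lower}. It remains to bound the last bracket below by $\Phi(t)/4$ when $t>1$. We have $\varphi(r)\ge(r-1)^2/(2\max\{1,r\})$. If $s\ge t$, then $\varphi(s)\ge\varphi(t)\ge\Phi(t)/2$. If $s<t$, the bracket is at least $[(s-1)^2+(t-s)^2]/(2t)\ge\Phi(t)/4$.
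\end{proof}

\section{Gradient estimate and flat solutions}

The next estimate uses no continuity of $f$. Its proof follows the method of Ishii--Lions \cite{IL}.

\begin{lemma}\label{lem:gradient}
Let $u\in C^2(\overline B_R)$ be a $k$-convex solution of \eqref{eq:main}. Then
\begin{align}
 |Du(0)|&\le C\Big(R^{-1}\osc_{B_R}u+R\Big),\label{eq:grad}\\
 \osc_{B_{R/2}}Du&\le CR\fint_{B_R}\Delta u,\label{eq:osc}
\end{align}
where $C$ depends only on $n,k,l$, $\sup f$ and $\inf f$.
\end{lemma}

\begin{proof}
For \eqref{eq:grad}, by scaling and homogeneity it suffices to bound $|Du(0)|$ when $R=1$, $\osc u\le1$ and $F(D^2u)\le1$. Let $\omega(s)=s-s^{3/2}/3$. We show that for large $L$
\[ u(x)-u(y)-L\omega(|x-y|)-|x|^2-|y|^2\le0\quad\text{on }\overline B_1\times\overline B_1 , \]
which gives $|Du(0)|\le L$. Otherwise there is an interior maximum with $x\ne y$. Put
\[ e=\frac{x-y}{|x-y|},\qquad S=I-2e\otimes e,\qquad t=-L\omega''(|x-y|)\ge L/6 . \]
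The second variations of $(x,y)$ in the directions $(\xi,\xi)$, $(S\xi,\xi)$ and $(e,0)$ give
\begin{gather*}
 D^2u(y)\ge D^2u(x)-4I,\qquad D^2u(y)\ge SD^2u(x)S+4t\,e\otimes e-4I,\\
 u_{ee}(x)\le2-t .
\end{gather*}
The matrix $Z=\frac12(D^2u(x)+SD^2u(x)S)$ lies in $\Gamma_k$, and $Ze=u_{ee}(x)e$. Let $Z_s=Z+s(e\otimes e-I/n)$ for $0\le s\le t/2$. If $t\ge4$, the eigenvalue $\lambda_1$ of $Z_s$ in the direction $e$ is nonpositive. As long as $Z_s\in\Gamma_k$, we therefore have $\sigma_{k-1}\le\sigma_{k-1;1}$ and
\[ \frac{d}{ds}\sigma_k(Z_s)=\sigma_{k-1;1}-\frac{n-k+1}n\,\sigma_{k-1}\ge0 . \]
Thus $Z_{t/2}\in\Gamma_k$. Averaging the two matrix inequalities, we find $D^2u(y)\ge Z_{t/2}+(\frac t{2n}-4)I$. For large $L$ this contradicts $F(D^2u(y))\le1$.

For \eqref{eq:osc}, take $R=1$ and subtract a linear function so that $\int_{B_1}Du=0$. The Poincar\'e inequality and $|D^2u|\le\Delta u$ give $\int_{B_1}|Du|\le C\int_{B_1}\Delta u$. Fix $x\in B_1$, and let $d=(1-|x|)/4$ and $0<\varepsilon<1$. Comparing $u$ with its mollification at scale $\varepsilon d$, we get
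\[ \osc_{B_d(x)}u\le2\varepsilon d\sup_{B_{2d}(x)}|Du|+Cd(\varepsilon d)^{-n}\int_{B_1}|Du| . \]
By \eqref{eq:grad}, the number $J=\sup_{B_1}(1-|x|)^n|Du|$ satisfies
$J\le C\varepsilon J+C_\varepsilon\int_{B_1}\Delta u+C$.
We choose $\varepsilon$ small and recall that $\Delta u\ge c$.
\end{proof}

By Trudinger's theorem \cite{Tru}, the Dirichlet problem $Q(D^2v)=g$ in a ball $B$, with smooth boundary data and smooth positive $g$, has a $k$-convex solution $v\in C^\infty(\overline B)$. If $u\in C(\overline B)$ is a $k$-convex viscosity solution of \eqref{eq:main}, then
\begin{equation}\label{eq:compare}
 \sup_B|u-v|\le\sup_{\partial B}|u-v|+C\sup_B|f-g|,
\end{equation}
with $C$ depending on $n,k,l$, $B$ and positive lower bounds for $f,g$. To see this, use $v\pm t|x|^2$ as test functions, together with $F(X+tI)\ge F(X)+tF(I)$.

We also need Savin's theorem with a H\"older right-hand side. Results of this kind are known (see \cite{LZ}); we include the short reduction to \cite{Sav} by Caffarelli's iteration \cite{Caf}.

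\begin{lemma}\label{lem:flat}
Let $P$ be a quadratic polynomial with $D^2P\in\Gamma_k$. There is $\varepsilon>0$ with the following property. If $u$ is a $k$-convex viscosity solution of \eqref{eq:main} in $B_2$ with
\[ f(0)=Q(D^2P),\qquad \|u-P\|_{L^\infty(B_2)}+[f]_{C^{0,\alpha}(B_2)}\le\varepsilon, \]
then $u\in C^{2,\alpha}(B_{1/2})$.
\end{lemma}

\begin{proof}
The operator $Q$ is degenerate elliptic, and near $D^2P$ it is smooth and uniformly elliptic. By \cite[Theorem 1.1]{Sav}, a solution $v$ of $Q(D^2v)=Q(D^2P)$ in $B_1$ that is uniformly close to $P$ is close to $P$ in $C^{2,\alpha}(B_{1/2})$. Linear Schauder theory then gives
\begin{equation}\label{eq:savin}
 \|v-P\|_{C^3(B_{1/4})}\le C\|v-P\|_{L^\infty(B_1)} .
\end{equation}
The constants are uniform for $D^2P$ in compact subsets of $\Gamma_k$.

Suppose that $|u-P|\le\varepsilon'$ and $|f(x)-Q(D^2P)|\le\eta\varepsilon'|x|^\alpha$ in $B_1$, with $\eta\le1$ and $\varepsilon'$ small. Solve $Q(D^2v)=Q(D^2P)$ in $B_1$ with smooth boundary data within $\eta\varepsilon'$ of $u$. Let $P'$ be the second order Taylor polynomial of $v$ at $0$. Then $Q(D^2P')=Q(D^2P)$. By \eqref{eq:compare} and \eqref{eq:savin}, $|D^2P'-D^2P|\le C\varepsilon'$ and
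\[ |u-P'|\le C\varepsilon'(\eta+\theta^3)\le\varepsilon'\theta^{2+\alpha}\quad\text{in }B_\theta, \]
once $\theta$ and then $\eta$ are fixed small. So $\theta^{-2}u(\theta x)$ satisfies the same hypotheses with $\theta^\alpha\varepsilon'$ in place of $\varepsilon'$. Under iteration the Hessians move by at most $C\varepsilon'$ in total, and $u$ is $C^{2,\alpha}$ at the origin. If $\varepsilon$ is small, the argument applies uniformly at every point of $B_{1/2}$, after adding a small multiple of $|x|^2$ to $P$.
\end{proof}

\section{Nested cutoffs and the energy estimate}

In this section $u$ is a smooth $k$-convex solution of \eqref{eq:main} on $\overline B_4$. Constants depend only on $n,k,l,\alpha$, $\inf f$, $\|f\|_{C^{0,\alpha}}$ and $\|u\|_{L^\infty}$. For $x\in B_2$ and $0<h\le h_0:=1/10$, let $\delta_h\ge0$ be given by \eqref{eq:delta}, and set
\[ \cD_h(x)=\fint_{B_h(x)}\Phi\Big(\frac{\Delta u(y)}{\Delta u(x)}\Big)\,dy . \]
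The mean of $u$ over $\partial B_t(x)$ has derivative $c_nt^{1-n}\int_{B_t(x)}\Delta u$ in $t$. Together with the invariance of $\delta_h$ under adding affine functions to $u$, this gives
\begin{equation}\label{eq:twosided}
 ch^2\fint_{B_{h/2}(x)}\Delta u\ \le\ \delta_h(x)\ \le\ h\osc_{B_h(x)}Du .
\end{equation}
Combining \eqref{eq:twosided} with \eqref{eq:osc}, we obtain
\begin{equation}\label{eq:scales}
 \delta_h(x)\le C\,\frac hH\,\delta_H(x)\qquad\text{if }4h\le H\le h_0 .
\end{equation}

\begin{lemma}\label{lem:operator}
There are a function $W>0$ and positive definite Lipschitz matrix fields $A_h$ on $B_2$, $0<h\le h_0$, such that
\begin{gather}
 A_h\le CA_H\ \text{ for }h\le H,\qquad \int_{B_2}(W+\tr A_{h_0})\le C,\label{eq:A1}\\
 |\diver A_h\cdot\xi|\le Ch^{\alpha-1}\big(W\,A_h\xi\cdot\xi\big)^{1/2}
 \quad\text{a.e., for all }\xi\in\R^n,\label{eq:A2}\\
 A_h:D^2\delta_h\ge c\,\cD_h-Ch^\alpha W.\label{eq:A3}
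\end{gather}
\end{lemma}

\begin{proof}
Let $\Lambda=[f]_{C^{0,\alpha}}$ and
\begin{equation}\label{eq:minorant}
 g_h(x)=\min_{y\in\overline B_4}\big\{f(y)+\Lambda h^{\alpha-1}|x-y|\big\}.
\end{equation}
Then $0\le f-g_h\le\Lambda h^\alpha$ and $|Dg_h|\le\Lambda h^{\alpha-1}$. Moreover $g_h$ is positive and increases as $h$ decreases. Evaluating at $D^2u$, define
\[ W=\sigma_l,\qquad A_h=T_{k-1}-g_hT_{l-1}=G+(f-g_h)T_{l-1}. \]
Then $G\le A_h\le A_H\le T_{k-1}$. The local mass bounds $\int_{B_2}\sigma_j(D^2u)\le C\|u\|_{L^\infty(B_4)}^j$, $j\le k$, of \cite{TW} give \eqref{eq:A1}. Since $\diver A_h=-T_{l-1}Dg_h$, Lemma~\ref{lem:ell} gives \eqref{eq:A2}.

Let $X=D^2u(x)$ and $Y=D^2u(y)$ with $y\in B_h(x)$. We have $T_{l-1}(X):(Y-X)\ge-l\sigma_l(X)$ and $|\log(f(y)/f(x))|\le Ch^\alpha$. Lemma~\ref{lem:concave} therefore yields
\[ A_h(x):(Y-X)\ge c\,\Phi(\tr Y/\tr X)-Ch^\alpha\sigma_l(X). \]
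Averaging over $y$ gives \eqref{eq:A3}.
\end{proof}

\begin{proposition}[Energy estimate]\label{prop:energy}
There is an integer $N\ge4$, with the same dependence as the other constants, such that the following holds. Let $h_i=N^{-i}h_0$, $K\ge1+100\osc_{B_4}u$, and
\[ Z_i=\big\{x\in B_{3/2}:\ \delta_{h_j}(x)\le Kh_j^{2-\alpha}\ \text{ for }0\le j\le i\big\}. \]
Then
\[ \int_{Z_i}\cD_{h_i}\,dx\le CKh_i^\alpha\qquad\text{for all }i\ge1 . \]
\end{proposition}

\begin{proof}
Put $b=N^{1-\alpha}$. Until $N$ is chosen, constants are independent of $N$.

\medskip\noindent\textbf{Step 1. The cutoffs.}
Fix $\chi_0\in C_c^\infty(B_2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_{3/2}$. Fix a smooth $\eta:\R\to[0,1]$ that equals $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. Define
\[ v_i=1+\frac{\delta_{h_i}}{Kh_i^{2-\alpha}},\qquad
 \chi_i=\chi_{i-1}\,\eta(v_i)\ \ (i\ge1),\qquad
 E_i=\int A_{h_i}D\chi_i\cdot D\chi_i . \]
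Then $\chi_{i-1}=1$ on $Z_i$, and $E_0\le C$ by \eqref{eq:A1}. On the support of $\chi_{i-1}$ we have $v_{i-1}\le3$; for $i=1$ this follows from the choice of $K$. By \eqref{eq:scales},
\begin{equation}\label{eq:vbound}
 1\le v_i\le Cb\qquad\text{on the support of }\chi_{i-1}.
\end{equation}

\medskip\noindent\textbf{Step 2. A Caccioppoli inequality.}
Fix $i\ge1$, and write $h=h_i$, $v=v_i$, $\chi=\chi_{i-1}$, $A=A_h$ and $|\xi|_A^2=A\xi\cdot\xi$. By \eqref{eq:A3},
\begin{equation}\label{eq:vsub}
 A:D^2v\ge\frac{c\,\cD_h}{Kh^{2-\alpha}}-Ch^{2\alpha-2}W .
\end{equation}
Integration by parts, \eqref{eq:A2} and Young's inequality give
\begin{align*}
 \int\chi^2v^{1/2}A:D^2v
 &=-\frac12\int\chi^2v^{-1/2}|Dv|_A^2-2\int\chi v^{1/2}AD\chi\cdot Dv\\
 &\qquad-\int\chi^2v^{1/2}\diver A\cdot Dv\\
 &\le-\frac14\int\chi^2v^{-1/2}|Dv|_A^2
 +C\int v^{3/2}\big(|D\chi|_A^2+h^{2\alpha-2}\chi^2W\big).
\end{align*}
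We insert \eqref{eq:vsub} on the left, and use \eqref{eq:vbound} and \eqref{eq:A1} on the right. The result is
\begin{equation}\label{eq:cacc}
 \int\chi^2v^{-1/2}|Dv|_A^2+\frac1{Kh^{2-\alpha}}\int\chi^2\cD_h
 \le Cb^{3/2}\big(E_{i-1}+h^{2\alpha-2}\big).
\end{equation}

\medskip\noindent\textbf{Step 3. The recursion.}
Since $v\le3$ wherever $\eta'(v)\ne0$, \eqref{eq:A1} and \eqref{eq:cacc} imply
\[ E_i\le CE_{i-1}+C\int\chi^2v^{-1/2}|Dv|_A^2\le C_1b^{3/2}\big(E_{i-1}+h_i^{2\alpha-2}\big). \]
Put $e_i=h_i^{2-2\alpha}E_i$. As $h_i^{2-2\alpha}=b^{-2}h_{i-1}^{2-2\alpha}$, this says
\[ e_i\le C_1b^{-1/2}e_{i-1}+C_1b^{3/2}. \]
Because $\alpha<1$, we can fix $N$ so that $C_1b^{-1/2}\le1/2$. The sequence $e_i$ is then bounded, and the right side of \eqref{eq:cacc} is at most $Ch^{2\alpha-2}$. The second term on the left gives the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

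Let $\Sigma$ be the set of points that have no neighborhood in which $u$ is $C^{2,\alpha}$. The theorem is local. After translation and quadratic rescaling, we may assume that $\overline B_4\subset\Omega$ and consider only $\Sigma\cap B_1$.

\medskip\noindent\textbf{Step 1. Approximation.}
Mollify $f$ and the boundary values of $u$, and solve the Dirichlet problem in $B_4$. By \eqref{eq:compare}, this gives smooth solutions $u_\nu\to u$ uniformly, to which Section~4 applies with uniform constants. By \eqref{eq:grad}, $u$ is locally Lipschitz. The functions $\Delta u_\nu$ converge weakly to the Radon measure $\mu=\Delta u\ge c\,dx$. From \eqref{eq:osc} we get, for the essential oscillation,
\begin{equation}\label{eq:osclimit}
 \osc_{B_r(x)}Du\le Cr^{1-n}\mu(B_{3r}(x)),\qquad x\in B_1,\quad r<1/3 .
\end{equation}
For $M\in\mathbb N$ let
\[ S_M=\{x\in B_1:\ \mu(B_r(x))\le Mr^{n-\alpha}\ \text{ for all }0<r<1\}. \]
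At points of $B_1\setminus\bigcup_MS_M$ the upper $(n-\alpha)$-density of $\mu$ is infinite. By the Vitali covering lemma, these points form an $\mathcal H^{n-\alpha}$-null set. So it suffices to estimate the dimension of $\Sigma\cap S_M$ for fixed $M$.

Let $x\in S_M$, $h\le h_0$ and $|y-x|\le h$. By \eqref{eq:osclimit}, the function $\delta_h$ associated with $u$ satisfies $\delta_h(y)\le CMh^{2-\alpha}$. Fix $K>CM$ admissible in Proposition~\ref{prop:energy} for all $u_\nu$. By uniform convergence, for each $i$ and all large $\nu$, the set $Z_i$ associated with $u_\nu$ contains the $h_i$-neighborhood of $S_M$.

\medskip\noindent\textbf{Step 2. Counting cubes.}
Take nested grids of half-open cubes of side $h_i/(3n)$, translated so that $\mu$ charges none of their faces. For a grid cube $R$, let $R^*$ be the concentric open cube of triple side, and put
\[ a(R)=\frac{\mu(R^*)}{|R^*|},\qquad
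 \vartheta(R)=\frac{|\mu-a(R)\,dx|(R^*)}{\mu(R^*)} . \]
Let $\mathcal R_i$ be the family of cubes of the $i$-th grid that meet $S_M$. We claim that
\begin{equation}\label{eq:count}
 \sum_{R\in\mathcal R_i}\vartheta(R)^2\le CKh_i^{\alpha-n}.
\end{equation}
Write $w=\Delta u_\nu$ and $\bar w=\fint_{R^*}w$. We use the Cauchy--Schwarz inequality, the identity $\Phi(t)+\Phi(1/t)=t+1/t-2$, and $\operatorname{diam}R^*\le h_i$:
\begin{align*}
 \Big(\fint_{R^*}\frac{|w-\bar w|}{\bar w}\Big)^2
 &\le\fint_{R^*}\frac{(w-\bar w)^2}{\bar w\,w}
 =\fint_{R^*}w\ \fint_{R^*}\frac1w-1\\
 &=\fint_{R^*}\fint_{R^*}\Phi\Big(\frac{w(y)}{w(x)}\Big)\,dy\,dx
 \le Ch_i^{-n}\int_{R^*}\cD_{h_i}.
\end{align*}
The cubes $R^*$, $R\in\mathcal R_i$, have bounded overlap and lie in $Z_i$ for large $\nu$. We sum over $R$, apply Proposition~\ref{prop:energy}, and let $\nu\to\infty$. Since $\bar w\to a(R)$ and the total variation on an open set is lower semicontinuous, \eqref{eq:count} follows.

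Fix $\varepsilon>0$. By \eqref{eq:count}, at most $CKh_i^{\alpha-n-2\varepsilon}$ cubes of $\mathcal R_i$ have $\vartheta(R)>h_i^\varepsilon$. Let $\mathcal B$ be the set of points that belong to such cubes for infinitely many $i$. For $s>n-\alpha+2\varepsilon$ the series $\sum_ih_i^{s+\alpha-n-2\varepsilon}$ converges. Hence
\[ \dim_{\mathcal H}\mathcal B\le n-\alpha+2\varepsilon . \]

\medskip\noindent\textbf{Step 3. The remaining points are regular.}
Let $x_0\in S_M\setminus\mathcal B$, and let $R_i\in\mathcal R_i$ contain $x_0$. Since $R_{i+1}^*\subset R_i^*$, for large $i$ we have
\[ |a(R_{i+1})-a(R_i)|\le N^n\vartheta(R_i)\,a(R_i)\le N^nh_i^\varepsilon\,a(R_i). \]
As $\sum h_i^\varepsilon<\infty$, the numbers $a(R_i)$ converge to a finite limit $a$. Also $B_{h_i/(3n)}(x_0)\subset R_i^*$ and $\vartheta(R_i)\to0$. Therefore
\begin{equation}\label{eq:lebesgue}
 |\mu-a\,dx|(B_r(x_0))=o(r^n)\qquad\text{as }r\to0 .
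\end{equation}
Let $U_r(x)=r^{-2}u(x_0+rx)-\ell_r(x)$, where the affine function $\ell_r$ is chosen so that $U_r(0)=0$ and $\int_{B_1}DU_r=0$. By \eqref{eq:osclimit} and \eqref{eq:lebesgue}, there is a constant $C'$ such that $|DU_r(x)|\le C'(1+|x|)$ on any fixed ball, for all small $r$. Along a sequence $r\to0$, the functions $U_r$ converge locally uniformly to a function $P$ on $\R^n$ of at most quadratic growth. By \eqref{eq:lebesgue}, $\Delta P=a$, so $P$ is a quadratic polynomial. The stability of viscosity solutions gives $D^2P\in\Gamma_k$ and $Q(D^2P)=f(x_0)$.

The right-hand side $f(x_0+r\,\cdot)$ has H\"older seminorm $O(r^\alpha)$. Thus Lemma~\ref{lem:flat} applies to some $U_r$, and $x_0\notin\Sigma$. We have shown that $\Sigma\cap S_M\subset\mathcal B$. Since $\varepsilon$ is arbitrary, the theorem follows. \qed

\section{The Lagrangian mean curvature equation}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
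The preceding proof used the equation only through smooth solvability, the bound $\Delta u\ge c$, \eqref{eq:compare}, and Lemmas~\ref{lem:gradient}, \ref{lem:flat} and \ref{lem:operator}. We verify these for \eqref{eq:lag}. Working in a small ball and rescaling, we may assume that
\[ \frac{(n-2)\pi}2+\delta\le\psi\le\frac{n\pi}2-\delta\quad\text{on }\overline B_4 \]
for some $0<\delta<1$, and that $\Lambda=[\psi]_{C^{0,\alpha}}$ is small in terms of $\delta$.

\medskip\noindent\textbf{Step 1. The results of Section 3.}
The set $\mathcal C=\{X:\Theta(X)\ge(n-2)\pi/2+\delta\}$ is convex \cite{Yuan}. If $X\in\mathcal C$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, then $\sum_i\operatorname{arccot}\lambda_i\le\pi-\delta$. Consequently
\[ \lambda_n\ge-K_0:=-\cot\delta,\qquad \lambda_{n-1}\ge c,\qquad
 \lambda_{n-1}+\lambda_n\ge c, \]
and $1+|X|\le C\tr X$. Solutions are thus semi-convex, and \eqref{eq:grad} follows. The proof of \eqref{eq:osc} is unchanged.

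Smooth solvability holds in the presence of a subsolution \cite{CPW}. In a ball $B_R$, one obtains a subsolution by adding a large multiple of $|x|^2-R^2$ to an extension of the boundary data. If $X\in\mathcal C$ and $\Theta(X)\le n\pi/2-\delta$, then $|\lambda_n|\le C$, so $|\Theta(X+tI)-\Theta(X)|\ge c|t|$ for $|t|\le1$. This gives \eqref{eq:compare} whenever the two phases are close, which is the only case we used. Lemma~\ref{lem:flat} then follows as before.

\medskip\noindent\textbf{Step 2. Quantitative concavity.}
We refine the concavity of $-e^{-L\Theta}$ found in \cite{CPW}. Let $X\in\mathcal C$ be diagonal, let $\xi$ be a symmetric matrix, and put $\eta_i=\xi_{ii}/(1+\lambda_i^2)$. Then $D\Theta:\xi=\sum_i\eta_i$ and
\[ -D^2\Theta(\xi,\xi)=\sum_{i,j}\frac{(\lambda_i+\lambda_j)\xi_{ij}^2}{(1+\lambda_i^2)(1+\lambda_j^2)}
 \ge2\sum_i\lambda_i\eta_i^2 . \]
If $\lambda_n<0$, write $|\lambda_n|=\cot\theta$ with $\delta<\theta<\pi/2$. Then $\sum_{i<n}\operatorname{arccot}\lambda_i\le\theta-\delta$. Since $\tan$ is superadditive and $(\log\tan)'\ge2$,
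\[ |\lambda_n|\sum_{i<n}\lambda_i^{-1}\le\frac{\tan(\theta-\delta)}{\tan\theta}\le e^{-2\delta}. \]
For either sign of $\lambda_n$, the Cauchy--Schwarz inequality gives
\[ \eta_n^2\le e^{\delta}\Big(\sum_{i<n}\lambda_i^{-1}\Big)\sum_{i<n}\lambda_i\eta_i^2
 +C\Big(\sum_i\eta_i\Big)^2 . \]
Hence, for a large constant $L$,
\[ 2\sum_i\lambda_i\eta_i^2+L\Big(\sum_i\eta_i\Big)^2
 \ge c\sum_i(1+|\lambda_i|)\eta_i^2\ge c\,\frac{(\tr\xi)^2}{(\tr X)^3}. \]
So $-e^{-L\Theta(X)}+c/\tr X$ is concave on $\mathcal C$ for small $c>0$. Let $V=\det(I+X^2)^{1/2}\ge c\tr X$. The tangent inequality at $X$ gives, for $Y\in\mathcal C$,
\begin{equation}\label{eq:lagconcave}
 V(I+X^2)^{-1}:(Y-X)\ge c\,\Phi(\tr Y/\tr X)-CV|\Theta(Y)-\Theta(X)| .
\end{equation}

\medskip\noindent\textbf{Step 3. The operators $A_h$.}
Define $g_h$ by \eqref{eq:minorant} with $\psi$ in place of $f$, and put $\epsilon=\psi-g_h\in[0,\Lambda h^\alpha]$. Let $X=D^2u$. The cofactor matrix of $I+iX$ is divergence free and equals $Ve^{i\psi}(I-iX)(I+X^2)^{-1}$. Set $W=V$ and
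\[ A_h=\operatorname{Re}\big(e^{-ig_h}\operatorname{cof}(I+iX)\big)
 =V(\cos\epsilon\,I+\sin\epsilon\,X)(I+X^2)^{-1}. \]
Since $\Lambda$ is small, the eigenvalues of $A_h$ are comparable to $V(1+\epsilon\lambda_j^+)/(1+\lambda_j^2)$. Moreover $V\le C\det((K_0+1)I+X)$. The integral of this determinant over $B_2$ is the volume of the image of $B_2$ under $(K_0+1)x+Du$, which is bounded. This proves \eqref{eq:A1}. Next,
\[ \diver A_h=V(\sin\epsilon\,I-\cos\epsilon\,X)(I+X^2)^{-1}Dg_h, \]
which gives \eqref{eq:A2}. Finally,
\[ A_h=(\cos\epsilon-K_0\sin\epsilon)\,V(I+X^2)^{-1}+\sin\epsilon\;VB,
 \qquad B=(X+K_0I)(I+X^2)^{-1}. \]
The first coefficient lies in $[1/2,1]$. Also $0\le B\le CI$ and $B:X\le C$, so $B:(Y-X)\ge-C$ for $Y\in\mathcal C$. Averaging \eqref{eq:lagconcave} over $Y=D^2u(y)$, $y\in B_h(x)$, now gives \eqref{eq:A3}.
\end{proof}

\section{Hessian estimate with H\"older right-hand side}

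\begin{proof}[Proof of Theorem \ref{thm:estimate}]
The hypothesis $\beta>1-2/m$ means that $\frac{1+\beta}{1-\beta}>m-1$. Fix $J\ge1$ with $\frac{1+\beta}{1-\beta}>m-1+\frac2J$. Let $x_0$ maximize $(1-|x|)^J\lambda_{\max}(D^2u)$, and put
\[ M=\lambda_{\max}(D^2u(x_0)),\qquad d=(1-|x_0|)/2 . \]
Then $|D^2u|\le CM$ in $B_d(x_0)$. We may assume that $(2d)^JM\ge1$, and it suffices to bound $M$.

Let $K=1+[Du]_{C^{0,\beta}}$, and define $\rho$ by $K\rho^{\beta-1}=M/8$. If $M$ is large, then $\rho\le d/2$. Set
\[ \omega(L)=\frac M4\Big(L-\frac{L^{1+\alpha}}{2\rho^\alpha}\Big),\qquad
 \kappa(x)=\frac\gamma2|x-x_0|^2,\qquad \gamma=\frac{8K\rho^\beta}{d^2}. \]
For $|x-x_0|\le d/2$, $|e|=1$ and $p,q\ge0$ with $L:=p+q\le\rho$, consider
\[ \Psi=q\,u(x+pe)+p\,u(x-qe)-L\,u(x)-pq\,[\omega(L)+\kappa(x)] . \]
The first three terms add up to $pq$ times the difference of two average slopes of $u$, so their sum is at most $pqKL^\beta$. Hence $\Psi\le0$ if $pq=0$, if $L=\rho$, or if $|x-x_0|=d/2$. On the other hand, $\Psi>0$ when $x=x_0$, $e$ is a top eigenvector of $D^2u(x_0)$, and $p=q$ is small. So $\Psi$ has a positive interior maximum. At this maximum let
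\[ X=D^2u(x),\qquad Y=\frac qL\,D^2u(x+pe)+\frac pL\,D^2u(x-qe)\in\Gamma_k . \]

Varying $x$ alone gives $Z:=X-Y+\gamma LI\ge0$. Varying $p$ alone gives $u_{ee}(x+pe)\le2\omega'+p\omega''\le2\omega'$. The same holds at $x-qe$, so $Y_{ee}\le2\omega'(L)$. The variation $(x+se,p-s,q+s)$, which fixes the two endpoints, gives
\[ LX_{ee}\ge2\omega+2\kappa-2(p-q)\kappa_e-\gamma pq\ge2\omega-2\gamma L^2 . \]
Therefore
\begin{equation}\label{eq:gain}
 \tr Z\ge Z_{ee}\ge2\Big(\frac\omega L-\omega'\Big)-\gamma L
 =\frac{\alpha M}4\Big(\frac L\rho\Big)^\alpha-\gamma L .
\end{equation}

The concavity of $\log Q$ gives $\log Q(Y)\ge\log f(x)-CL^\alpha$, and then
\[ D\log Q(X):Z\le CL^\alpha+\gamma L\tr D\log Q(X). \]
By Lemma~\ref{lem:ell}, $\tr Z\le CM^2L^\alpha+CM^m\gamma L$. We compare this with \eqref{eq:gain} and use $L\le\rho$ and $d^{-2}\le4M^{2/J}$:
\[ 1\le CM\rho^\alpha+CM^{m-1}\gamma\rho
 \le CM^{1-\frac\alpha{1-\beta}}+CM^{m-1+\frac2J-\frac{1+\beta}{1-\beta}} . \]
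Both exponents are negative, so $M\le C$.
\end{proof}

\section{Singular solutions}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
We use the one-variable ansatz of \cite{JL}, with a Cantor set in place of a point. Let $c_j=\binom{n-1}j$ and $x=(x_1,x')$. If $U''>0$, then $u=U(x_1)+|x'|^2/2$ satisfies
\begin{equation}\label{eq:ansatz}
 Q(D^2u)=g\Big(\frac1{U''(x_1)}\Big),\qquad g(s)=\frac{c_{k-1}+c_ks}{c_{l-1}+c_ls}.
\end{equation}
Since $l\ge1$, the function $g$ is smooth and positive on $[0,\infty)$.

Let $E\subset[0,1]$ be the symmetric Cantor set whose $j$-th generation consists of $2^j$ intervals of length $r_j$, where $r_j^{1-\alpha}=2^{-j}(j+1)^{-2}$. Then $\mathcal H^{1-\alpha}(E)=0$. For every $s<1-\alpha$, the natural probability measure on $E$ gives an interval $I$ mass at most $C_s|I|^s$. Thus $\dim_{\mathcal H}E=1-\alpha$. With $d(t)=\operatorname{dist}(t,E)$, summation over the gaps yields
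\[ \int_0^1d^{-\alpha}\,dt\le C\sum_j2^jr_j^{1-\alpha}<\infty . \]
Define
\[ U(t)=|t|+\int_0^t(t-s)\,d(s)^{-\alpha}\,ds,\qquad f(x)=g\big(d(x_1)^\alpha\big). \]
Then $f$ is positive and belongs to $C^{0,\alpha}(\overline B_2)$. Let $\zeta_\varepsilon$ be an even mollifier supported in $[-\varepsilon,\varepsilon]$, and define $U_\varepsilon\in C^2$ by
\[ U_\varepsilon''=2\zeta_\varepsilon+(d^\alpha+\varepsilon)^{-1},\qquad U_\varepsilon(0)=U_\varepsilon'(0)=0 . \]
Then $U_\varepsilon\to U$ locally uniformly. Since $0\in E$, also $1/U_\varepsilon''\to d^\alpha$ uniformly. By \eqref{eq:ansatz} and stability, $u=U(x_1)+|x'|^2/2$ is a convex viscosity solution of \eqref{eq:main}. It is not differentiable on $\{x_1=0\}$. Off $E\times\R^{n-1}$ we have $u_{11}=d^{-\alpha}$. So the singular set is $(E\times\R^{n-1})\cap B_2$, which has dimension $n-\alpha$.

In the same way, $U(x_1)+A|x'|^2/2$ solves \eqref{eq:lag} with
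\[ \psi=\frac\pi2-\arctan\big(d(x_1)^\alpha\big)+(n-1)\arctan A , \]
and this phase is supercritical for large $A$.

Finally, take $U_\varepsilon''=(t^2+\varepsilon^2)^{-\alpha/2}$ in \eqref{eq:ansatz}, as in \cite{JL}. The resulting smooth solutions are bounded in $C^{1,1-\alpha}(B_1)$. Their right-hand sides are bounded in $C^{0,\alpha}(B_1)$ and bounded away from zero, while $u_{11}(0)=\varepsilon^{-\alpha}\to\infty$.
\end{proof}

\end{document}
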